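\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{A linear bound in the existence theorem for plane curves with prescribed ordinary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\f}[1]{\mathcal{#1}}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\step}{\medskip\noindent$\bullet$ }

\begin{document}
\maketitle

\section*{Introduction}

Fix positive integers $d,m_1,\ldots,m_r$ and general points $P_1,\ldots,P_r$ of the complex projective plane. Let $\f L$ be the system of curves of degree $d$ with multiplicity at least $m_i$ at $P_i$, and let
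$$e=\max\Bigl(-1,\ \frac{d(d+3)}2-\sum\frac{m_i(m_i+1)}2\Bigr)$$
be its expected dimension.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $m_i\le m$ for all $i$ and $d\ge Cm$, then $\f L$ has dimension $e$. If moreover $e\ge0$, the general curve of $\f L$ is irreducible, has an ordinary $m_i$-fold point at each $P_i$, and is smooth elsewhere.
\end{theorem}

Mignon \cite{Mi} obtained these conclusions for $d\ge \mathbf d'(m)$, and reported the value $\mathbf d'(m)=2(38(m+2))^{2^{m-1}}$. Theorem \ref{main} replaces this doubly exponential bound by a linear one.

The main point is the description of the curve when $e$ is small. For $e=0$ the curve does not move, and its smoothness is not given by Bertini's theorem. Existence criteria which apply to all multiplicities, such as those in \cite{KT} and in the survey \cite{GS}, need systems of large dimension. The equality $\dim\f L=e$ has been studied much more. It holds in large degree by \cite{AH}, and it is known under the conjectured hypotheses for multiplicities at most $11$ \cite{DJ} and for equal multiplicities at most $42$ \cite{Du}. Nagata's conjecture was recently proved by OpenAI \cite{O1,O2}; it gives a lower bound for the degree of a member of $\f L$, but does not describe its singularities. I know of no earlier polynomial bound for the full statement of Theorem \ref{main}.

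Linear growth is the best possible: for $d=3m$ and nine points of multiplicity $m\ge2$, the only member of $\f L$ is a multiple cubic. The conjecture of Hirschowitz recalled in \cite{Mi} predicts the bound $3m+1$. That value is not reached here. The constant given by the proof is very large, and I have not computed it.

\medskip
\noindent\emph{\textbf{Strategy of the proof}}

Suppose that $e=0$ and that the curve has an unwanted singular point. We let sixteen groups of points collide. Twelve of the limit schemes have a parameter which moves a single condition. Differentiating with respect to these parameters, as in Terracini's lemma, turns the singular point into a base point of a larger system. Further differentiations remove conditions until a base point is plainly impossible. Mignon's proof also works by enlarging the system, through a Horace specialization.

Each step needs a vanishing theorem, for schemes slightly more general than unions of fat points. We first obtain it up to a boundary term, from the nefness of certain classes of square zero. Two degenerations then remove the boundary term.

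The shearing of a lattice polygon by a degenerating elliptic curve (Lemma \ref{ell}) or by a node (Lemma \ref{shear}) is the key idea of \cite{O1,O2}; see the expositions \cite{Te,It}. Varying the weights at a node goes back to \cite{CFKLRS}. I also use monomial degenerations as in \cite{Du}, degeneration to a normal cone as in \cite{CM}, and collisions as in \cite{Bi,Ev}. Lemma \ref{pade} is a difference analogue of Shidlovskii's lemma \cite{Sh}. All these steps are proved below.

\medskip
\noindent\emph{\textbf{Contents}}

Section 1 fixes the language. Section 2 constructs the nef classes, and Section 3 the degenerations. The vanishing theorem is proved in Section 4, and Theorem \ref{main} in Section 5.

\section{Schemes of given type}

Let $\f O=\C\{x,y\}$, with maximal ideal $\m$. A \emph{nearly fat point} is an ideal $I$ with $\m^\mu\subset I\subset\m^{\max(\mu-4,0)}$. The least such $\mu$ is its \emph{size}, and $I$ is \emph{fat} if $I=\m^\mu$. A \emph{type} $\f Z$ is a finite family of nearly fat points, and $|\f Z|$ is the sum of their colengths. A \emph{realization} $Z$ of $\f Z$ on a surface is obtained by choosing distinct points and local coordinates at them. Only finitely many jets of the coordinates matter.

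Let $V$ be a finite-dimensional space of holomorphic functions on a connected surface. We call $V$ \emph{injective}, \emph{surjective} or \emph{of maximal rank} for $\f Z$ if the map $V\to\f O_Z$ is so for general $Z$. The general rank is unchanged by shrinking the surface, changing coordinates, or multiplying $V$ by a nonzero function. It can only drop when $V$ is replaced by a limit of the same dimension. We write $V\leadsto V'$ if $V'$ is obtained by such operations.

Let $\Pol_\ell$ denote the polynomials of degree $<\ell$ in one variable. The nonvanishing of Wronskians gives the following fact.

\medskip
\noindent(W) \emph{For a finite-dimensional $U\subset\C[t,t^{-1}]$ and general $c$, all the maps $U\to\C[t]/(t-c)^b$ have maximal rank. Hence the substitution $t\mapsto c+\eps t$ sends $U$ to $\Pol_{\dim U}$ as $\eps\to0$.}
\medskip

In particular a homogeneous ideal of $\C[x,y]$ degenerates, under linear coordinate changes, to the \emph{standard} ideal with the same Hilbert function. By this I mean the ideal whose part of each degree consists of the forms divisible by some power of $y$.

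Let $V_D$ be the space of polynomials in $x,y$ of degree $<D$. For $0\le c\le D/4$, define $V_{D,c}$ by replacing the monomials $x^iy^{D-1-i}$ of $V_D$, for $0\le i<c$, by the monomials $x^{D-i}y^i$. Thus $V_{D,0}=V_D$ and $V_{D-1}\subset V_{D,c}\subset V_{D+1}$. A type is \emph{regular} if all the $V_{D,c}$ have maximal rank.

\begin{lemma}\label{merge}
Let $G\subset\f Z$ be a family of fat points for which all $V_D$ have maximal rank, and write $|G|=\binom{M+1}2+b$ with $0\le b\le M$. Then
$$I_{M,b}=\m^{M+1}+y^b\m^{M-b}$$
is a flat limit of realizations of $G$. A space $V$ has maximal rank for $\f Z$ if it does for both types obtained by replacing $G$ by $\m^M$ or by $\m^{M+1}$.
\end{lemma}

\begin{proof}
Contract a general realization of $G$ by homotheties. The limit is a homogeneous ideal between $\m^{M+1}$ and $\m^M$, and the associated standard ideal is $I_{M,b}$. So we may replace $G$ by $I_{M,b}$. If $V$ is injective with $\m^M$, we are done. Otherwise it is surjective with $\m^M$, and the kernel maps with maximal rank to $\m^M/\m^{M+1}$. Apply (W), the direction $y=0$ being general.
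\end{proof}

We call this replacement \emph{merging} $G$. Both outcomes must be treated; the new size is within $2$ of $\sqrt{2|G|}$. Points of bounded size can be merged thanks to the following result.

\begin{proposition}[\cite{AH}, Corollary 1.2]\label{AH}
For every $m$ there is $N$ such that all $V_D$ have maximal rank for any family of at least $N$ fat points of size at most $m$.
\end{proposition}

\section{Nef classes of square zero}

Let $L$ be a real class on a surface, with $L^2=0$, which is positive on some nef class. If $L$ is not big, it is nef. Indeed, if $L\cdot B<0$ for a curve $B$, then $(L-\eps B)^2>0$ for small $\eps>0$, so $L-\eps B$ and $L$ are big.

\subsection{Forms on ruled surfaces}

A \emph{model} is a compact Riemann surface $\Gamma$ with a rank two bundle $\f E$ of degree $0$, a marked point $p$, and a coordinate and a frame near $p$. A \emph{form} of degree $n$ is a nonzero meromorphic section $f$ of $\Sym^n\f E$ without poles outside $p$. It defines a curve on $\p(\f E)$. Near $p$ write $f=\sum_{j\le n}f_j(z)y^j$. For $f_j\ne0$ let $k_j$ be its pole order at $p$, and put
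$$\deg_sf=\max(k_j+sj).$$
For a series in local coordinates $(z',y')$, let $v_s$ be the minimum of $i+sj$ over its monomials $z'^iy'^j$. Thus $v_1$ is the multiplicity.

The \emph{elliptic model} has $\Gamma=\C^*/\tau^\Z$, $p=1$ and $\f E=\f O\oplus\f N$, where $\f N$ is flat with multiplier $u$. Its forms satisfy $f_j(\tau z)=u^jf_j(z)$ and $k_j\ge0$. We give it the point $P=(z_0,1)$, with coordinates $(z-z_0,y-1)$, and take $(\tau,u,z_0)$ very general.

\begin{lemma}\label{ell}
Let $0<s\le1$ and $\lambda>0$. Let $\Delta$ be a convex polygon of area $s\lambda^2/2$ which is the union of two triangles (one may be flat) along a side of vertical extent $q\lambda$, with $q$ a positive integer. Let $f$ be a form on the elliptic model such that $\Delta$ contains all the segments $[0,k_j]\times\{j\}$. Then $v_s(f)\le s\lambda$ at $P$.
\end{lemma}

\begin{proof}
Otherwise, by semicontinuity, a form with pole orders at most $k_j$ and $v_s>s\lambda$ exists for all $(\tau,u,z_0)$. Choose $\alpha$ so that the shear $(k,j)\mapsto(k+\alpha j,j)$ takes the common side to a translate of $\lambda(1,q)$. Let $\Delta'$ be the image of $\Delta$. Take $\tau>0$ and $u=\tau^\alpha$.

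Put $\vartheta(z)=(1-z)\prod_{l\ge1}(1-\tau^lz)(1-\tau^l/z)$. The Laurent coefficients of $\vartheta^{k_j}f_j$ satisfy $c_{i+k_j}=\pm\tau^{i-\alpha j}c_i$. As $\tau\to0$, normalized forms therefore have a nonzero limit $\sum y^j(1-z)^{-k_j}g_j(z)$, where the exponents of $g_j$ lie in $[\alpha j,\alpha j+k_j]$. Put $z=z_0x$ and let $z_0\to0$. We obtain a nonzero Laurent polynomial $g(x,y)$ with exponents in $\Delta'$ and $v_s(g)>s\lambda$ at $(1,1)$.

Put $w=xy^q$ and write $g=(w-1)^a\sum_l y^lh_l(w)$, with some $h_l(1)\ne0$. The polygon $\Delta'$ has lattice width $s\lambda$ across the direction $(1,q)$. Its chords in that direction decrease linearly from $\lambda$ to $0$ on either side of the common side. So the $l$ with $h_l\ne0$ lie in an interval of length $s(\lambda-a)$. Hence $\sum h_l(1)y^l$ vanishes at $1$ to an order $b\le s(\lambda-a)$. As $s\le1$, the valuation $v_s$ is also monomial in $(x-1,w-1)$. Thus $v_s(g)\le b+sa\le s\lambda$, a contradiction.
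\end{proof}

We build other models by gluing along a tree of curves. At a node joining $\Gamma$ and $\Gamma'$, take coordinates $z,z'$ on discs of radius $2$ and glue by
$$zz'=t,\qquad y'=t^sy\qquad(t>0\text{ small}).$$
We call $s$ the \emph{exponent} of the node. Let $\|\cdot\|_\Gamma$ be the sup norm on $\Gamma$ outside the unit discs around its nodes. It is taken for a fixed metric on the bundle, twisted by the pole allowed at the marked point.

\begin{lemma}\label{glue}
Let $f_t$ be forms of fixed degree and bounded pole order, with $t\to0$. Along a subsequence, $f_t/\|f_t\|_\Gamma$ tends to a nonzero meromorphic section $f_\Gamma$ on each component. If $f_\Gamma$ contains the monomial $z^{-k}y^j$ at a node, then for some $c>0$
$$\|f_t\|_{\Gamma'}\ge c\,t^{-k-sj}\|f_t\|_\Gamma,\qquad\text{and}\qquad v_s(f_{\Gamma'})\ge k+sj.$$
\end{lemma}

\begin{proof}
On the neck, $z^{-k}y^j=t^{-k-sj}z'^ky'^j$. By Cauchy's inequalities, its coefficient in $f_t$ is bounded by a constant times each of $\|f_t\|_\Gamma$ and $t^{k+sj}\|f_t\|_{\Gamma'}$. Suppose that $\|f_t\|_\Gamma$ is at least a fixed power of $t$ times the largest norm. Then these bounds give a nonzero meromorphic limit on $\Gamma$, and the first inequality. That inequality passes the supposition to the neighbours of $\Gamma$. We can therefore start from the component of largest norm and reach all the others. Finally, a monomial $z'^iy'^l$ of $f_{\Gamma'}$ gives $\|f_t\|_\Gamma\ge c\,t^{i+sl}\|f_t\|_{\Gamma'}$, whence $i+sl\ge k+sj$.
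\end{proof}

The glued model depends holomorphically on $\log t$. So if forms with given degree, pole orders and multiplicities do not exist for all $t$, they exist for only countably many $t$. After each gluing we fix a value of $t$ outside all these countable sets.

\subsection{Small weights on a few fibres}

Let $0<\delta_1\le\cdots\le\delta_r$ and $A_i=\delta_1^2+\cdots+\delta_i^2$. We call this family \emph{$h$-small} if, for some $R$, we have $A_i\le R\delta_i^2$ for all $i$ and $20R\delta_r\le h$. In that case $A_r\le h^2/400$.

\begin{proposition}\label{ruled}
Let $(\delta_i)$ be a union of at most $100$ families which are $h$-small, and put $A=\sum\delta_i^2$. There is a model of genus at most $400$, with distinct points $P_i$ lying on at most $200$ fibres of $\p(\f E)$, such that
$$L=hB+\frac A{2h}F-\sum\delta_iE_i$$
is nef on the blow-up. Here $B$ is the tautological class and $F$ the class of a fibre.
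\end{proposition}

\begin{proof}
We first treat one family.

\step\emph{A dissection.} Put $\rho_i=\delta_i^2/A_i\ge1/R$ and $h_i=h\sqrt{A_i/A_r}$. Then $\rho_i\le2\rho_{i+1}$, and both $\delta_i/h_i$ and $\delta_r/h$ are at most $\rho_i/20$. Starting from $\alpha_0=0$, we can thus choose $\alpha_i\in\alpha_{i-1}+\delta_i\Z$ with
$$1-\frac{3\rho_i}{20}\le\frac{\alpha_i}{h_i}\le1-\frac{\rho_i}{10}\quad(i<r),\qquad h-\delta_r\le\alpha_r\le h.$$
Put $s=A_r/\alpha_r^2<1$, $\beta_0=0$ and $\beta_i=A_i/(s\alpha_i)$. We have $\alpha_i\beta_i=(\alpha_rh_i/h)^2$ and $\alpha_i\alpha_{i+1}\ge(1-\rho_{i+1}/2)h_ih_{i+1}\ge h_i^2$. Hence $\alpha_i<\beta_i\le\alpha_{i+1}$ for $0<i<r$, and $\beta_r=\alpha_r$.

Use the ordinate $a=\alpha_r-j$. For $0<i<r$, let $\kappa_i$ be the affine function of $a$ with $\kappa_i(\alpha_i)=s\alpha_i$ and $\kappa_i(\beta_i)=0$. Define $\Delta_i$ in the $(k,a)$-plane by
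$$0\le k\le sa,\qquad a\le\alpha_r,\qquad k\le\kappa_i,\qquad k\le sa-\kappa_{i-1},$$
omitting undefined conditions. Its vertices are $(0,\alpha_{i-1})$, $(s\beta_{i-1},\beta_{i-1})$, $(s\alpha_i,\alpha_i)$ and $(0,\beta_i)$. Its area is $\delta_i^2/2$. The segment joining the first and third vertices has vertical extent in $\delta_i\Z$.

\step\emph{A model of genus two.} Glue two elliptic models $\Gamma_0,\Gamma_1$, at their marked points and with exponent $0$, to $\p^1$ with the trivial bundle. Mark the point $\infty\in\p^1$. Choose affine functions $\phi_i$ of $j$ with $\phi_{i+1}-\phi_i=2\kappa_i-sa$. Their slopes $\eta_i$ are distinct. Put $P_i=(z_0,t^{\eta_i})$ over $\Gamma_i$, the index of $\Gamma_i$ being read modulo $2$.

Call a form \emph{$\lambda$-singular} if its multiplicity at every $P_i$ exceeds $\lambda\delta_i$. I claim that such a form satisfies
\begin{equation}\label{e1}
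\deg_sf>\lambda s\alpha_r .
\end{equation}
I write the proofs of (\ref{e1})--(\ref{e3}) for $\lambda=1$. In general one multiplies the polygons and the constant terms of the $\phi_i$ by $\lambda$.

Suppose that there are counterexamples with $t\to0$. The bundle is split, so Lemma \ref{glue} applies to each nonzero $f_j$ separately. Let $k$ be the pole order of its limit on $\Gamma_i$. Its limit on $\p^1$ has order at least $k$ at one node and a pole of order at most $sa$ at $\infty$. So it has order at most $sa-k$ at the other node, and
$$\|f_j\|_{\Gamma_{i\pm1}}\ge c\,t^{sa-2k}\|f_j\|_{\Gamma_i}.$$
Also $0\le k\le sa$, since the order at the other node is nonnegative.

Along a subsequence, choose $i$ maximizing $\max_jt^{\phi_i(j)}\|f_j\|_{\Gamma_i}$. The normalized limit of $\sum t^{\phi_i(j)}f_jy^j$ is a form on $\Gamma_i$ with multiplicity $>\delta_i$ at $P$. For each of its nonzero terms, maximality gives $sa-2k+\phi_{i\pm1}-\phi_i\ge0$. These are the last two inequalities defining $\Delta_i$. This contradicts Lemma \ref{ell}, applied with the values $1$ and $\delta_i$ for $s$ and $\lambda$.

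\step\emph{Two more handles.} Glue this model, at its marked point and with exponent $s$, to the point $P$ of a new elliptic model. Put $s'=A_r/h^2$. On the result, $\lambda$-singular forms satisfy
\begin{equation}\label{e2}
\deg_{s'}f>\lambda s'h .
\end{equation}
Otherwise (\ref{e1}) and Lemma \ref{glue} give a limit on the new elliptic curve with $v_s>s\alpha_r$ at $P$. It has no pole over $z_0$. Indeed, on the genus two side each coefficient $f_j$ is a section of a line bundle of degree $0$, and the maximum principle for a flat metric bounds it on the neck in terms of its values on $|z'|=1$. Now apply Lemma \ref{ell} to the triangle with vertices $(0,0)$, $(s'h,0)$, $(0,h)$. It has area $s\alpha_r^2/2$, and we cut it from the origin to the point of height $\alpha_r$ on the opposite side. This gives a contradiction.

Glue in the same way to a fourth elliptic model, with exponent $s'$. Then $\lambda$-singular forms of degree $n\le\lambda h$ satisfy
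\begin{equation}\label{e3}
\deg_0f>\lambda A_r/(2h).
\end{equation}
Otherwise the limit has $v_{s'}>s'h$ at $P$, and so has no pole there, as $n\le h$. This contradicts Lemma \ref{ell} for the rectangle $[0,A_r/(2h)]\times[0,h]$, cut along a diagonal.

\step Finally, glue the genus four models of all the families to one $\p^1$, with exponent $0$, and mark $\infty$. Counting the zeros of the limit on $\p^1$ shows that (\ref{e3}) holds with $A$ in place of $A_r$. Since bigness is an open numerical condition, $L$ is not big. As $L^2=0$, it is nef.
\end{proof}

\subsection{Hirzebruch surfaces}

On $\F_T$, $T\ge1$, let $H$ be the class of a section with $H^2=T$. From now until the end of Section 4, $k=1000$.

\begin{proposition}\label{nef}
Let $(\delta_i)$ be as in Proposition \ref{ruled}. Put $w_i=h-\delta_i$ for $r$ of the indices and $w_i=\delta_i$ for the others. Suppose that $\sigma=r-k^2T$ is even and at least $1600$. If the class $khH+\kappa F-\sum w_iE_i$ has square zero, it is nef on the blow-up of $\F_T$ at very general points.
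\end{proposition}

\begin{proof}
Take the model of Proposition \ref{ruled}, of genus $g\le400$. Since $A\le h^2/4$, we have $L\cdot(B-aF)<0$ for $a\ge1$, so $\f E$ is semistable. Twist $\f E$ by a line bundle of degree $\sigma/2\ge2g$. It becomes globally generated, so the general member of the associated linear system is an irreducible section $\Sigma$ with $\Sigma^2=\sigma$. By Riemann--Roch, some member contains all the fibres through the $P_i$. Moving this member in a pencil, we may put the $r$ chosen points on an irreducible $\Sigma$ and the others in very general position. Nefness persists at very general members of the family.

Perform elementary transformations at these $r$ points. The new ruled surface $S$ has a section of square $-k^2T<2-2g$. Its complement is thus the total space of a line bundle $\f N$ of degree $k^2T$. Let $H'$ be the zero section. In the new basis $L=hH'+k\kappa F-\sum w_iE_i$, the coefficient of $F$ being determined by $L^2=0$.

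Write $\f N=\f A^{kT}$, where $\deg\f A=k>2g$. A base point free pencil in $|\f A|$ and a general section of $\f A^T$ map $\Gamma$ birationally onto a curve $\Phi=0$ of class $kH$ in $\F_T$. Filter $H^0(akH+bF)$ by the powers of $\Phi$, and put $\Phi=\eps y$ near a smooth point of this curve. As $\eps\to0$, the space tends to a subspace of $\bigoplus_{j\le a}y^jH^0(\f N^{a-j}\otimes\f A^b)$. So if $akH+bF-\sum c_iE_i$ is effective at general points, the numerical class $aH'+kbF-\sum c_iE_i$ is effective on the blow-up of $S$.

If the class in the statement were big, this would happen with $a<\lambda h$, $b<\lambda\kappa$ and $c_i>\lambda w_i$ for some $\lambda>0$. The second class would then be negative on $L$, which is impossible.
\end{proof}

\section{Degenerations of trapezoids}

The \emph{trapezoid} of slope $T$, height $n$ and top $\kappa$ is
$$\Theta(T,n,\kappa)=\bigoplus_{0\le j<n}y^j\Pol_{\ell_j}(x),\qquad \ell_j=\kappa+T(n-1-j).$$
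It is the space of sections of $(n-1)H+(\kappa-1)F$ on $\F_T$. A \emph{cut trapezoid} is obtained by shortening the last row. It lies between two trapezoids $\Theta^-\subset\Theta^+$, of heights $n-1$ and $n$.

\begin{lemma}\label{rows}
(a) A cut trapezoid has maximal rank if $\Theta^-$ and $\Theta^+$ do.

(b) Let $a,T\ge1$. A cut trapezoid with rows of lengths $\ell_j$, where $\Theta^+$ has top at least $aT$, degenerates to the cut trapezoid of slope $a^2T$ with rows of lengths $\ell_{aj}+\cdots+\ell_{aj+a-1}$.

(c) For $2\le\mu\le D/2$, the space $V_{D,c}\cap\m^\mu$ degenerates to a cut trapezoid of slope $4$. The corresponding $\Theta^\pm$ have height $(D-\mu)/2+O(1)$ and top $2\mu+O(1)$.
\end{lemma}

\begin{proof}
(a) We may assume that $\Theta^-$ is injective and $\Theta^+$ surjective. The kernel of $\Theta^+\to\f O_Z$ then embeds in the last row. Shortening this row imposes vanishing at $x=\infty$. The action of $SL_2$ on $\F_T$ moves $\infty$ to a general point, and (W) applies.

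(b) Put $\Phi=y^a-x$. The elements $\Phi^jx^iy^l$ with $l<a$ and $i<\ell_{aj+l}$ form a basis. Use $(y,\Phi)$ as coordinates and contract $\Phi$. The basis tends to the distinct monomials $\Phi^jy^{ai+l}$. Apply (W) in $y$.

(c) The monomials $x^iy^j$ with $i-j=s$ form an unbroken string, of length $h_s$ say. Expanding at $xy=1$ gives the limit $\bigoplus_l Y^l\langle x^s: h_s>l\rangle$. Then (W) gives rows of lengths $\#\{s:h_s>l\}$. Passing from $V_D$ to $V_{D,c}$ changes $c$ of the $h_s$ from $1,\ldots,c$ to $0,\ldots,c-1$, and $c$ others in the opposite way. So the row lengths do not depend on $c$. They are $2D-1-4l$ for $l<\lfloor(D-\mu)/2\rfloor$, followed by a row of length $\mu+1$ if $D-\mu$ is odd.
\end{proof}

For $\theta\ge0$, put $\beta_j=\lfloor\theta\ell_j\rfloor$ and define the \emph{sheared trapezoid}
$$\Theta^\theta(T,n,\kappa)=\bigoplus_{j<n}y^jz^{-\beta_j}\Pol_{\ell_j}(z).$$

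\begin{lemma}\label{shear}
If $T\ge2$ and $0\le\theta\le1/(4T)$, then $\Theta(T,2n,\kappa)\leadsto\Theta^\theta(4T,n,2\kappa+T)$.
\end{lemma}

\begin{proof}
Let $\lambda_j$ be the row lengths of the first space, so that $\ell_j=\lambda_{2j}+\lambda_{2j+1}$. Increasing $\theta$ slightly, we make it irrational without changing the $\beta_j$. Note that $\beta_j\le\lambda_{2j+1}<\lambda_{2j}$.

Put $\Phi=y^2-(x^2-4t)(1+x)$. As in Lemma \ref{rows}(b), the space degenerates to $\bigoplus\Phi^jW_j$, where $W_j$ is the restriction of $\Pol_{\lambda_{2j}}(x)+y\Pol_{\lambda_{2j+1}}(x)$ to $\Phi=0$. This curve contains the annulus
$$x=z_1+z_2,\qquad y=(z_1-z_2)\sqrt{1+x},\qquad z_1z_2=t.$$
On it, an element of $W_j$ has an expansion $\sum_{i\ge0}c_iz_1^i+\sum_{i>0}c_{-i}z_2^i$, holomorphic in $t$.

At $t=0$, the $c_i$ with $-\beta_j\le i<\ell_j-\beta_j$ are coordinates on $W_j$. Indeed, if they vanish on $A+yB$, comparing the two branches gives $A=x^{\beta_j+1}A_1$ and $B=x^{\beta_j}B_1$. Then $A_1+\sqrt{1+x}\,B_1$ vanishes to order $\ell_j-2\beta_j-1$. It is a combination of that many distinct powers of $1+x$, so it is zero.

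Take the dual basis for small $t$, and put $z_1=t^\theta z$, $z_2=t^{1-\theta}/z$. Since $\beta_j<\theta\ell_j<\beta_j+1$, the chosen indices carry smaller powers of $t$ than all the others. So $W_j$ tends to $z^{-\beta_j}\Pol_{\ell_j}(z)$.
\end{proof}

The next lemma reduces a problem on a sheared trapezoid to one on a strip of bounded width.

\begin{lemma}\label{strip}
Let $K\ge0$ and $\kappa\ge n+K$. Put $\Theta_a=\Theta(T+2,n,\kappa-n+1+a)$.

(a) $\Theta(T,n,\kappa)\leadsto\Theta_0$.

(b) Suppose that $\Theta_{-K}$ is injective and $\Theta_K$ is surjective for $\f Z$. There are integers $n\ge b_0\ge\cdots\ge b_{2K}=0$, with $\sum b_i-Kn=|\f Z|-\dim\Theta_0$, such that the following holds for all $0\le\theta\le1/T$. The space $\Theta^\theta(T,n,\kappa)$ has maximal rank provided that the map
\begin{equation}\label{e4}
\bigoplus_{j<n}y^jz^{-\beta_j}\Pol_K(z)\longrightarrow\f O_{(1,1)}\big/\bigl((z-1)^i(y-1)^{b_i}:0\le i\le2K\bigr)
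\end{equation}
has maximal rank.
\end{lemma}

\begin{proof}
Put $x=z-1$. Let $\f M$ be the space of binary forms $\sum f_j(z)X_1^jX_0^{n-1-j}$ whose coefficients are rational functions, regular outside $0,1,\infty$, with $\mathrm{ord}_0f_j\ge-\beta_j$ and $\mathrm{ord}_\infty f_j\ge\beta_j+1$. Dividing row $j$ by $x^{\ell_j}$ identifies $\Theta^\theta$ with
$$\f M\cap x^{-\ell_0}\Sym^{n-1}\langle X_0,x^TX_1\rangle,$$
where brackets denote a $\C\{x\}$-module.

Let $1/p+1/p'=1$ and $U=(x+p)X_0-pzX_1$. The substitution
$$X_0\mapsto U/x,\qquad X_1\mapsto\bigl(-p'X_0+(x+p')X_1\bigr)/x$$
has determinant $1$. One off-diagonal entry vanishes at $0$ and the other at $\infty$. Since $\beta_j-\beta_{j+1}\in\{0,1\}$, the substitution preserves $\f M$. It transforms $\Theta^\theta$ into
$$V=\f M\cap x^{-N}\Sym^{n-1}\langle U,x^{T+2}X_1\rangle,\qquad N=\ell_0+n-1 .$$
Put $Y=x^{T+2}X_1/U$, and view $V$ inside $\bigoplus_{j<n}\C\{x\}Y^j$ through $f\mapsto x^Nf/U^{n-1}$. Give $x,Y$ the weights $1,T+2$. Then $\Theta_a$ is spanned by the monomials of weight $<N+a$.

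The kernel of the truncation $V\to\Theta_{-K}$ is the space $\f M_K$ of elements of $\f M$ with a pole of order at most $K$ at $z=1$. It has dimension $Kn$, so the truncation is onto. For $K=0$, weighted contraction now proves (a).

For (b), fix a general realization $Z$. For $0\le i<2K$, consider the elements of $\Theta_{i-K+1}$ vanishing on $Z$. Their parts of weight $N-K+i$ form a subspace $J_i$ of $\Pol_n(Y/x^{T+2})$. Let $b_i$ be its codimension. Multiplication by $x$ gives $J_i\subset J_{i+1}$, and the hypotheses give the value of $\sum b_i$.

Contract $Z$ to the origin with our weights. The conditions imposed by $Z$ tend to the following ones: the terms of weight $<N-K$ vanish, and the part of weight $N-K+i$ lies in $J_i$. By (W) and the substitutions $Y\mapsto\eps Y+cx^{T+2}$, we may further degenerate each $J_i$ to $\Pol_{n-b_i}$.

The first conditions cut out $\f M_K$. On $\f M_K$, the others say that $x^Kf$ lies in the ideal $(x^iU^{b_i})_{0\le i\le2K}$. With $y=X_1/X_0$, the space $x^K\f M_K$ is the source of (\ref{e4}). As $p\to1$, the curve $U=0$ tends to $y=1$. So if (\ref{e4}) has maximal rank, so do these conditions for $p$ near $1$.
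\end{proof}

\begin{lemma}\label{pade}
Let $K\ge1$ and $q=24K^3$. Let $(e_j)$ be a sequence of period $q$ taking $q$ distinct values, and let
$$S=\{(j,e_j+l):0\le j<n,\ 0\le l<K\}.$$
Suppose that $n\ge b_0\ge\cdots\ge b_{2K-1}\ge0$ and $|\sum b_i-Kn|\ge n/3$. If $n$ is large in terms of $K$, the evaluation of $\langle t^a\xi^i:a<b_i\rangle$ on $S$ has maximal rank.
\end{lemma}

\begin{proof}
Let $A_j\subset\Pol_{2K}(\xi)=\C^{2K}$ be the subspace vanishing at $e_j,\ldots,e_j+K-1$. It has dimension $K$, and:
\begin{itemize}
\item[(i)] each subspace $W\subset\C^{2K}$ is transversal to $A_j$ for all but $n/(6K)$ indices $j<n$;
\item[(ii)] no $A_j$ contains a nonzero vector supported on the first $K$ coordinates.
\end{itemize}
For (i), the Casorati determinant of $\min(K,\dim W)$ independent elements of $W$ is a nonzero polynomial of degree at most $2K^2$. So at most $2K^2$ classes modulo $q$ are exceptional.

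Suppose first that $\sum b_i\le(K-\frac13)n$. Let $\Lambda$ be the module of vectors $P\in\C[t]^{2K}$ with $P(j)\in A_j$ for $0\le j<n$. Let $W_\nu$ be the $\C(t)$-span of those with $\deg P_i<b_i+\nu q$ for all $i$. We must show that $W_0=0$.

If not, $W_\nu=W_{\nu+1}\neq0$ for some $\nu<2K$. The operator
$$P(t)\mapsto P(t+q)\prod_{n-q\le j<n}(t-j)$$
preserves $\Lambda$, so $W_\nu$ is stable under $t\mapsto t+q$. Its reduced echelon basis is then periodic, hence constant. Thus $W_\nu=W\otimes\C(t)$ for some $W\subset\C^{2K}$.

Suppose that $\dim W\le K$, and let $P\in\Lambda$ have $\deg P_i<b_i$. By (i), $P$ has at least $n-n/(6K)$ zeros. For $i\ge K$ we have $b_i\le n-n/(3K)$, so $P_i=0$. By (ii), $P$ vanishes at all $j$, so $P=0$. This is a contradiction.

Suppose that $\dim W>K$. Choose a basis of $W_\nu$ among its defining vectors, and take a nonzero maximal minor. Its degree is at most $\sum b_i+4K^2q$. By (i), it vanishes to order at least $K$ at $n-n/(6K)$ points or more. This is impossible for large $n$.

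Now suppose that $\sum b_i\ge(K+\frac13)n$. A nonzero element of the dual of the cokernel gives vectors $\gamma_j\in A_j^\perp$, not all zero, with $\sum_j\gamma_{ji}j^a=0$ for $a<b_i$. Put
$$P(t)=\prod_{j<n}(t-j)\cdot\sum_{j<n}\frac{\gamma_j}{t-j}.$$
Then $P\ne0$, $P(j)\in A_j^\perp$ and $\deg P_i<n-b_i$. After reversing the order of the coordinates, the $A_j^\perp$ satisfy (i) and (ii). The preceding argument gives a contradiction.
\end{proof}

\begin{proposition}\label{remove}
Let $T\ge2$, $\kappa\ge2T$ and $2\kappa\ge n+K$. Put
$$\Theta=\Theta(T,2n,\kappa),\qquad\Theta_a=\Theta(4T+2,n,2\kappa+T-n+1+a).$$
Suppose that $\Theta_{-K}$ is injective and $\Theta_K$ surjective. Then $\Theta$ has maximal rank in each of the following cases:

(a) $K=1$;

(b) $\bigl||\f Z|-\dim\Theta\bigr|\ge n/2$, and $n$ is large in terms of $K$.
\end{proposition}

\begin{proof}
By Lemmas \ref{shear} and \ref{strip}, it suffices to find $\theta\le1/(4T)$ for which (\ref{e4}) has maximal rank.

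(a) Take $\theta=1/\ell_{b_1-1}$, or $\theta=0$ if $b_1=0$. Then $\beta_j\ne0$ exactly for $j<b_1$. The conditions on $\sum c_jy^jz^{-\beta_j}$ are that $\sum\beta_jc_jy^j$ and $\sum c_jy^j$ vanish at $1$ to orders $b_1$ and $b_0$. The first is equivalent to $c_j=0$ for $j<b_1$. The second then has rank $\min(b_0,n-b_1)$.

(b) Take $\theta=1/(4Tq)$ with $q=24K^3$. Then $e_j=-\beta_j-j/q$ is as in Lemma \ref{pade}. Put $y'=yz^{1/q}$. Among polynomials of degree $<n$ in $y$, the ideal in (\ref{e4}) lies between the two analogous ideals in $(z-1,y'-1)$ with exponents $\min(b_i+2K,n)$ and $\max(b_i-2K,0)$, for $i<2K$. For these ideals, use the coordinates $\log z,\log y'$. The matrix of the map becomes $\bigl(j^a(e_j+l)^i\bigr)$. By Lemma \ref{pade}, both maps are injective or both are surjective.
\end{proof}

\section{A vanishing theorem in linear degree}

A family is \emph{$R$-sparse} if each interval $[u,2u)$ contains the sizes of at most $R$ of its members. Recall that $k=1000$. For an integer $\nu\ge k$, put
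$$a=\nu k+1,\qquad Q=16\nu ka,\qquad N(\nu)=(Q+1)^2+2 .$$

\begin{proposition}\label{local}
For each $\nu\ge k$ there is $\eta=\eta(\nu)\in(0,1]$ with the following property. For every $R$ there is $\eps>0$ such that, for large $m$, a type is regular whenever it consists of $N(\nu)$ fat points with sizes in $[m,(1+\eta)m]$ and an $R$-sparse family with sizes at most $\eps m$.
\end{proposition}

\begin{proof}
Constants in $O(\cdot)$ depend on $\nu$ and $R$. Terms $o(1)$ are made small by the choice of $\eta$, then $\eps$, then $m$.

It suffices to treat $V_{D,c}$ for $D=\sqrt{2|\f Z|}+O(1)$. Put one large point, of size $\mu$, at the origin. We must show that $V_{D,c}\cap\m^\mu$ has maximal rank for the remaining type $\f Z'$. We have
$$D-\mu=(1+\delta+o(1))Qm,\qquad \delta=\frac{\sqrt{N(\nu)}-1}Q-1,\qquad 0<\delta<\frac1{Q(Q+1)}.$$
Four shapes of trapezoids will occur:
$$
\begin{array}{c|c|c|c}
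\text{shape}&\text{slope}&\text{height}&\text{top}\\ \hline
\mathrm A&4a^2&8\nu k&2a\\
\mathrm B&T_1=16a^2+2&4\nu k&4\\
\mathrm C&4\nu^2T_1&2k&8\nu\\
\mathrm D&T_2=16\nu^2T_1+2&k&16\nu-k
\end{array}
$$
The actual height is the entry times $(1+\delta+o(1))m$. The actual top is the entry times $m$, up to an error of at most $m/100$. All dimensions are $|\f Z'|+O(m)$.

Apply Lemma \ref{rows}(c), then (b) with the factor $a$, then (a). This reduces us to a trapezoid $\Theta$ of shape A. We may assume that $|\f Z'|=\dim\Theta$. For this, replace one large point by a larger or smaller nearly fat point, changing its size by $O(1)$. We now work from shape D back to shape A.

\step\emph{Shape D.} Let $n$ be the height, $h=(n+1)/k$ and $w_i=\mu_i+1$, where the $\mu_i$ are the sizes in $\f Z'$. The $r=N(\nu)-1$ large points have $h-w_i=(\delta+o(1))m$, and $r\delta<2$. These differences can therefore be divided into $50$ families which are $h$-small. The other $w_i$ form one more $h$-small family if $\eps$ is small. Moreover
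$$r-k^2T_2=2k(16\nu-k)+2 .$$
By Proposition \ref{nef}, the class $L=(n+1)H+\kappa^*F-\sum w_iE_i$ of square zero is nef.

The canonical class is $-2H+(T_2-2)F+\sum E_i$. So the Kawamata--Viehweg theorem shows that $\Theta(T_2,n,\kappa)$ is surjective when $\kappa>\kappa^*+T_2$. On the other hand,
$$L\cdot\Bigl((n-1)H+(\kappa-1)F-\sum(\mu_i-4)E_i\Bigr)\le(\kappa-\kappa^*)(n+1)+5\sum w_i .$$
As $\sum w_i=O(m)$, the trapezoid is injective when $\kappa\le\kappa^*-O(1)$. A trapezoid of dimension $|\f Z'|+O(m)$ has $\kappa=\kappa^*+O(1)$. Hence, for some $K=O(1)$, lowering its top by $K$ makes it injective and raising its top by $K$ makes it surjective.

\step\emph{Shape C.} By Proposition \ref{remove}(b), a trapezoid of shape C and even height has maximal rank if its dimension differs from $|\f Z'|$ by at least $km$.

\step\emph{Shape B.} Suppose that the dimension differs from $|\f Z'|$ by at least a third of the height, hence by at least $\frac43\nu km$. Apply Lemma \ref{rows}(b) with the factor $2\nu$. The result lies between two trapezoids of shape C and even height, whose dimensions differ by at most $17\nu m$. Both are injective or both are surjective. So our trapezoid has maximal rank.

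\step\emph{Shape A.} If the height of $\Theta$ is $2n$, the trapezoids $\Theta_{\pm1}$ of Proposition \ref{remove} have shape B and dimension $|\f Z'|\pm n$. Case (a) of that proposition applies.

If the height is odd, apply Lemma \ref{rows}(b) with the factor $2$. The last row of the result is about half full. So the dimensions of $\Theta^\pm$ differ from $|\f Z'|$ by about $2am$, which exceeds a third of their height. By Lemma \ref{strip}(a) they degenerate to shape B, and so they have maximal rank. Lemma \ref{rows}(a) concludes the proof.
\end{proof}

\begin{proposition}\label{vanish}
There is an absolute constant $C_1$ with the following property. Let $\f Z$ be a type with sizes at most $\mu$, in which at most $16$ members are not fat. Then $V_{D,c}$ has maximal rank whenever $D\ge C_1\mu$.
\end{proposition}

\begin{proof}
Put $N_0=N(k)$ and $\eta_0=\eta(k)$. Choose $\nu_1$ so that $N(\nu+1)/N(\nu)\le1+\eta_0/4$ for $\nu\ge\nu_1$. Choose $\nu_2$ with $N(\nu_2)\ge N_0N(\nu_1)$. Let $\eta\le\eta_0/4$ be positive and smaller than $\eta(\nu)$ for $\nu_1\le\nu\le\nu_2$. Let $m_*$ be a large constant.

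Call $N$ \emph{admissible} if any $N$ fat points with sizes in an interval $[m,(1+\eta)m]$, $m\ge m_*$, form a regular type. By Proposition \ref{local}, $N_0$ and $N(\nu_1),\ldots,N(\nu_2)$ are admissible. A sum of $N_0$ admissible numbers with ratios at most $1+\eta_0/4$ is admissible: merge the $N_0$ groups and apply Proposition \ref{local} with $\nu=k$. By induction, any sum of $N_0^l$ terms taken from $\{N(\nu),N(\nu+1)\}$ is admissible, for $\nu_1\le\nu<\nu_2$. So the admissible numbers have bounded gaps.

Below, ``bounded'' means bounded by an absolute constant. We may assume that $\mu$ exceeds a large constant. Divide $[m_*,\infty)$ into bands of ratio $1+\eta$. We merge in three stages; the argument applies to every outcome.

\step Merge $N_0$ fat points of one band, or a fixed large number of fat points of size $<m_*$ (Proposition \ref{AH}). Repeat as long as this is possible without exceeding the size $\mu$. The number of points decreases, so the process stops. Then $\f Z$ consists of an $R$-sparse family, with $R$ bounded, and of fat points lying in a bounded number of bands, with sizes comparable to $\mu$. If $|\f Z|<\frac12\dim V_D$, add fat points of size $\mu$ until $\frac12\dim V_D\le|\f Z|\le\dim V_D$.

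\step Let $\tau=\Lambda\mu$, with $\Lambda$ a large constant. In each of these bands, repeatedly merge an admissible number of points into one point with size in $[\tau,(1+\eta)\tau]$. Since the admissible numbers have bounded gaps, this is possible until a bounded number of points of the band remain.

\step Divide the new points into $N_0$ groups of the same admissible cardinality, leaving out a bounded number, and merge each group. We obtain $N_0$ fat points whose sizes are comparable to $\sqrt{|\f Z|}$ and have ratios at most $1+\eta_0$. All other members have size at most $2\tau$ and form an $R'$-sparse family, with $R'$ bounded. If $C_1$ is large, Proposition \ref{local} applies.
\end{proof}

\section{Proof of Theorem 1}

Proposition \ref{vanish} gives $\dim\f L=e$. The other conclusions of Theorem \ref{main} are open conditions on a member of $\f L$. Adding $e$ general simple points, we are therefore reduced to the following statement.

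\begin{theorem}\label{blown}
Suppose that $m_i\le m$, $d\ge Cm$ and $\sum m_i(m_i+1)=d(d+3)$. On the plane blown up at $r$ general points, the unique curve of class $dH-\sum m_iE_i$ is smooth, irreducible and transversal to every $E_i$.
\end{theorem}

\subsection{Two kinds of collisions}

For an ideal $I\subset\f O$ and a vector field $\xi$, define the ideals
$$I^-=I+\xi I,\qquad I^+=\{f\in I:\xi f\in I\}.$$
The field $\xi$ induces an isomorphism $I/I^+\simeq I^-/I$.

Let $C_2=\max(C_1+3,40)$. If $C$ is large, we can choose sixteen disjoint groups $G$ of our points for which the integer $M$ of Lemma \ref{merge} lies in $[C_2m,2C_2m]$. They are regular by Proposition \ref{vanish}. To each we attach a limit ideal $I$ and a field $\xi$. Recall that when a scheme is contracted with positive weights, the limit ideal is spanned by the highest-weight parts of its equations.

\step\emph{First kind} (twelve groups). If $b\ge1$, take $I=I_{M,b}$ and $\xi=x\partial_y$.

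If $b=0$, use the weights $1$ and $M/(M-1)$. The monomials of weight at most $M$ span $V_M+V_{M,1}$, and both summands map isomorphically to $\f O_G$. So the unique equation in this space involves both $x^M$ and $y^{M-1}$. After rescaling, the limit $I$ is spanned by $y^{M-1}-x^M$ and the monomials of degree at least $M$ other than $x^M$. Take $\xi=x\partial_x$.

In both cases $\dim I^-/I=1$.

\step\emph{Second kind} (four groups). Let $c=\lfloor M/4\rfloor\ge3m+3$. Use the weights $1$ and $1+1/(M-2c)$, perturbed slightly so that the limit is monomial. The monomials of $V_{M,c}$ have smaller weight than all others. They are independent on $G$, so none lies in the limit ideal. As $V_{M+1}$ is surjective, that ideal contains $\m^{M+3}$. Let $I$ be the associated standard ideal, and $\xi=x\partial_y$.

We have $\m^{M+3}\subset I\subset\m^{M-1}$. Every standard ideal $J$ in this range satisfies $\dim J^-/J\le4$, and $J^-$ is again standard and in this range. In degree $M$, the ideal $I$ has codimension at least $c$. It contains $y^M$, since $|G|<\binom{M+2}2$. So every $\xi$-stable ideal $J\supset I$ contains $\m^M$, and
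\begin{equation}\label{e5}
\dim J/I\ge 3m+3 .
\end{equation}

For large $C$, Proposition \ref{vanish} applies to $V=V_{d+1}$ and to all the types used below.

\subsection{Singular points and base points}

Fix a fat point $P$, of size $\mu$, in a type. A \emph{test point} $Q$ is either a point outside the support of the realization or a tangent direction at $P$. Let $\delta_Q\in V^*$ be the evaluation at $Q$ in the first case, and the $\mu$-th derivative at $P$ in the direction $Q$ in the second. We call $Q$ a \emph{base point} if $\delta_Q$ vanishes on the kernel of $V\to\f O_Z$. A type \emph{has a base point} if its general realization does.

\begin{lemma}\label{three}
Suppose that a type has a base point. Let $I_1,I_2,I_3$ be three of its members, other than $P$, with vector fields $\xi_1,\xi_2,\xi_3$. Suppose that $V$ is surjective after they are replaced by $I_1^+,I_2^+,I_3^+$. Then, for some $l$, the type obtained by replacing $I_l$ by $I_l^-$ has a base point.
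\end{lemma}

\begin{proof}
On a small open set of realizations, choose the base point $Q$ holomorphically. On $V$ we have $\delta_Q=\sum\varphi_l$, with unique functionals $\varphi_l\in(\f O/I_l)^*$ indexed by all the members.

Move the three members by the flows of their fields. Since $Q$ has at most two coordinates, some nonzero combination $\sum v_l\xi_l$ fixes it to first order. Differentiation gives
$$\sum\dot\varphi_l+\sum_{l\le3}v_l\,\varphi_l\circ\xi_l=0\quad\text{on }V.$$
This is a relation between the conditions of the enlarged type, which are independent. So $\dot\varphi_l+v_l\varphi_l\circ\xi_l=0$ for $l\le3$. If $v_l\ne0$, then $\varphi_l$ kills $\xi_lI_l$, hence $I_l^-$. One of the three indices works for a Zariski dense set of realizations.
\end{proof}

\begin{proposition}\label{special}
Replace at least fifteen of the groups by their limits. For a general realization of the resulting type $\f W$, the unique curve of degree $d$ is smooth outside the support. At each remaining fat point it has an ordinary singularity of the prescribed multiplicity.
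\end{proposition}

\begin{proof}
Let $f$ be the equation of the curve. If the statement fails, there is a test point $Q$ which is a singular point of $f$, or a multiple zero of its part of degree $\mu$ at some fat point $P$. Locally, $f$ and $Q$ depend holomorphically on the realization. Differentiating $\delta_Q(f)=0$, with $P$ fixed, gives $\delta_Q(\dot f)=0$.

Move one member $I$ of the first kind by the flow of $\xi$. Then $\dot f$ vanishes on the other members, and $\dot f+\xi f\in I$. Proposition \ref{vanish} gives $f\notin I^+$, so $\dot f\in I^-\setminus I$.

Let $\f W^-$ be obtained by replacing every member $I$ of the first kind by $I^-$. The equation $f$ and these derivatives are independent. By Proposition \ref{vanish}, they span the kernel for $\f W^-$. Hence $\f W^-$ has a base point, and $\dim V-|\f W^-|\ge12$.

Continue to replace members $I$ by $I^-\ne I$, as long as a base point persists. We allow members of the second kind, with $\xi=x\partial_y$, and fat points other than $P$, with $\xi=\partial_y$. For the latter, $(\m^a)^-=\m^{a-1}$ and $(\m^a)^+\supset\m^{a+1}$. Consider the type at which this process stops.

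One of its members of the second kind is $\xi$-stable. Otherwise Lemma \ref{three} would apply to three of them, because enlarging them adds at most $12$ conditions. By (\ref{e5}), the number of conditions is now at most $\dim V-3(m+1)$. So Lemma \ref{three} would apply to any three of the original fat points other than $P$, and at most two of these are left.

The type thus has at most $19$ members, each of size at most $2C_2m+3$. For large $C$, a product of general lines through them shows that it has no base point. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem 2}

Call a curve \emph{good} over a region if its strict transform is smooth and transversal to the exceptional curves there. A singular point could be lost in a collision. We exclude this by leaving one group uncollided at a time.

For $1\le l\le16$, take the closure of the realizations of the $l$-th group in the Hilbert scheme, and let $\f H_l$ be a resolution of it. Take a general realization of the type in which all the groups have collided. It lifts to a point $z^0\in\prod\f H_l$. Keep its other fat points fixed, and choose small disjoint balls $U_l$ around the sixteen collision points.

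On a product $\prod\Omega_l$ of small connected neighbourhoods of the $z_l^0$, there is a unique curve $C_z$, which varies holomorphically. By Proposition \ref{special} and compactness, we may assume that $C_z$ is good outside the union of smaller concentric balls.

Fix $l$ and a general $z_l\in\Omega_l$, and blow up the points of this group. Consider the set of $(z_{l'})_{l'\ne l}$ for which $C_z$ is not good over $U_l$. It is the image of an analytic set under a proper map, so it is analytic. By Proposition \ref{special} for the other fifteen groups, it does not contain $(z^0_{l'})_{l'\ne l}$. It therefore has measure zero.

By Fubini's theorem, $C_z$ is good over every $U_l$ for almost all $z$. Hence the curve is smooth and transversal to the $E_i$ at general points.

It remains to show that it is connected, and for this we may take the points very general. We have $\sum m_i\ge d(d+3)/(m+1)>3d$. So $w=(\sum m_i^2)^{1/2}$ satisfies $d/2<w<d$. Proposition \ref{vanish} shows that, for $w'<w$ rational and close to $w$, large multiples of $w'H-\sum m_iE_i$ are not effective. The class $wH-\sum m_iE_i$ has square zero and is not big, so it is nef. Therefore $L=dH-\sum m_iE_i$ is nef and big. The Kawamata--Viehweg theorem gives $H^1(-L)=0$, so the curve is connected. Being smooth, it is irreducible. \qed

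\end{document}
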